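# Lattice points on convex curves and the $\frac12$ dimensional length of the set of osculating circles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the number of lattice points on a convex arc with monotone curvature by the $\frac12$ dimensional length of the lightlike curve of its osculating circles. The determinant method behind this bound lowers the exponent $3/5$ of Swinnerton-Dyer and Schmidt to $4/7$. It gives the optimal exponent $1/2$ for curves with four derivatives, and it removes the $\varepsilon$ from the Bombieri–Pila bound for positively curved arcs with five.

## 1. Introduction

Jarník [Ja] proved that a strictly convex arc of length $\ell\ge1$ passes through $O(\ell^{2/3})$ points of $\mathbb Z^2$, and that this exponent is optimal. Smoother curves pass through fewer points. Put $\nu(\Gamma)=\#(\Gamma\cap\mathbb Z^2)$.

**Theorem 1.1** ([SD], [Sc]). *Let $\varepsilon>0$.*

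1. *If $\Gamma$ is a strictly convex arc of class $C^3$, then $\nu(t\Gamma)\ll_{\Gamma,\varepsilon}t^{3/5+\varepsilon}$ for $t\ge1$.*
2. *If $\Gamma$ is the graph of a function with $f'''\neq0$, and lies in a square of side $N\ge1$, then $\nu(\Gamma)\ll_\varepsilon N^{3/5+\varepsilon}$.*

Schmidt conjectured that $3/5$ can be replaced by $1/2$. The graph of $\sqrt x$ shows that no smaller exponent is possible.

Bombieri and Pila [BP] approached the conjecture by assuming more derivatives. They proved $\nu(t\Gamma)\ll t^{1/2+\varepsilon}$ for arcs of class $C^\infty$. Under the hypothesis $f^{(D)}\neq0$ they obtained a uniform bound $N^{1/2+\varepsilon_D}$, where $\varepsilon_D>0$ tends to $0$ as $D\to\infty$. Pila [Pi] reached $t^{1/2+\varepsilon}$ for arcs of class $C^{104}$ on which a certain determinant of derivatives does not vanish; see also [Hu2]. As far as we know, the exponent $3/5$ has not been improved for three derivatives, and no finite number of derivatives was known to give the exponent $1/2$ by itself. Recent accounts are in [Hua] and [Wu].

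We determine the optimal exponent for every number of derivatives from four on.

- For graphs with $f^{(D)}\neq0$ in a square of side $N$, we prove $\nu(\Gamma)\ll N^{1/2}\log^3N$ if $D\ge4$, and $\nu(\Gamma)\ll N^{4/7}\log^3N$ if $D=3$ (Theorem 6.2).
- For strictly convex arcs, we prove $\nu(t\Gamma)\ll t^{1/2}\log^4t$ in the class $C^4$, and $\nu(t\Gamma)\ll t^{4/7}\log^4t$ in the class $C^3$ (Theorem 6.3).
- For arcs of class $C^5$ with non-vanishing curvature, we prove the best possible bound $\nu(t\Gamma)\ll t^{1/2}$ (Theorem 7.2).

Schmidt's conjecture in its original form, with $D=3$, remains open.

Sections 4 and 5, which give the case $D=3$, use an idea of Langevin and O'Hara [LO]. The osculating circles of $\Gamma$ form a lightlike curve $\gamma$ in de Sitter space. They showed that, for smooth $\Gamma$, the sums
$$\sum_i\sqrt{\|\gamma(x_{i+1})-\gamma(x_i)\|}\tag{1.1}$$
converge, as the subdivision is refined, to a constant multiple of the conformal arc-length of $\Gamma$.

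We stop the subdivision at a finite stage. Each term of (1.1) controls the distance from the corresponding arc to two circles, and an arc close enough to a conic usually carries very few lattice points. If $V$ is the supremum of the sums (1.1), we obtain
$$\nu(\Gamma)\ll\big(\ell^{4/7}V^{2/7}+\ell^{1/2}\big)\log^3\ell$$
for convex arcs of length $\ell\geq2$ with positive monotone curvature (Corollary 5.2).

Section 2 treats a single arc close to a parabola, and section 3 treats the arcs whose slope is close to a fraction with small denominator. Section 4 describes the lightlike curves, and section 5 gives the estimate by their $\frac12$ dimensional length. Section 6 deals with three and four derivatives. Section 7 deals with five, and depends only on section 2.

We write $|J|$ for the length of an interval, and $\nu(f,G)$ for the number of lattice points on the graph of $f$ over a set $G$. The linear part of an affine function $L$ is denoted by $L_0$. Arcs are compact and regular. A convex arc is *strictly convex* if it contains no segment; its curvature may vanish. Implied constants are absolute in sections 2–5.

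## 2. Lattice points near an arc of a parabola

### 2.1 Determinants and leading forms

Let $S$ be a set of $n\ge1$ lattice points. Let $\mathcal P_m$ be the space of real functions on $S$ given by polynomials of degree at most $m$. If $\mathcal P_{m+1}=\mathcal P_m$, this space is stable under multiplication by $x$ and $y$, and so contains every function on $S$. Thus $\dim\mathcal P_m$ increases strictly until it reaches $n$.

Fix independent linear forms $X,Y$ with integer coefficients. Choose monomials $M_1,\dots,M_n$ in $X,Y$ so that, for each $m$, those of degree at most $m$ give a basis of $\mathcal P_m$. Then
$$\Delta=\det\big(M_j(z)\big)_{z\in S,\ 1\le j\le n}$$
is a non-zero integer. The sum of the degrees of the $M_j$ is
$$\Sigma(S)=\sum_{m\ge0}(n-\dim\mathcal P_m).\tag{2.1}$$
Since $\dim\mathcal P_m\le(m+1)^2$, we have
$$\Sigma(S)\ge\frac n2\Big\lfloor\sqrt{n/2}\Big\rfloor.\tag{2.2}$$

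**Lemma 2.1.** *Let $U,L$ be affine functions, and let $E$ be a quadratic polynomial with quadratic part $U_0^2$. Suppose that*
$$|L|\le1,\qquad|E|\le1,\qquad|U|\le R\tag{2.3}$$
*on $S$, where $R\ge1$. Suppose that each of $X,Y$ has the form $aU_0+bL_0$ with $|a|+|b|\le\eta$. Then*
$$|\Delta|\le n^{n/2}R^n\eta^{\Sigma(S)}.$$

**Proof.** A monomial $M$ of degree $m$ in $X,Y$ can be written as $\sum_ic_iU_0^iL_0^{m-i}$ with $\sum_i|c_i|\le\eta^m$. Put
$$\widetilde M=\sum_ic_i\,E^{\lfloor i/2\rfloor}\,U^{\,i-2\lfloor i/2\rfloor}\,L^{m-i}.$$
Then $|\widetilde M|\le R\eta^m$ on $S$.

The difference $M-\widetilde M$ has degree less than $m$. On $S$ it is therefore a linear combination of those $M_j$ whose degree is less than $m$. Replacing every $M_j$ by $\widetilde M_j$ thus multiplies the matrix by a triangular matrix with unit diagonal, and does not change $\Delta$. Hadamard's inequality gives the result. $\square$

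**Remark.** Integer determinants of monomials are the tool of [BP]. Replacing monomials by small polynomials with the same leading terms is a classical device in the theory of transfinite diameter ([Fe], [Za]). It is useful here because the large number $R$ has exponent only $n$, while the exponent of $\eta$ grows at least like $n^{3/2}$.

### 2.2 Intervals of type $(\mu,\beta)$

**Definition 2.2.** Let $f$ be of class $C^2$ and let $\mu,\beta>0$. A compact interval $J$ is *of type $(\mu,\beta)$* if $\mu\le f''\le4\mu$ on $J$ and there is a polynomial $P$ of degree at most $3$ such that
$$|f-P|\le\mu\beta^2\ \text{ on }J,\qquad|P'''|\,|J|^2\le\mu\beta.$$

This property is preserved when $J$ is replaced by a subinterval or $\beta$ is increased. Any interval on which $\mu\le f''\le4\mu$ is of type $(\mu,2|J|)$, since $P$ can be taken to be a tangent line.

The next lemma absorbs the cubic term of $P$ by tilting the axis of a parabola.

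**Lemma 2.3.** *Let $J=[x_0,x_0+\lambda]$ be of type $(\mu,\beta)$. There are $U,L,E$ as in Lemma 2.1 which satisfy (2.3) on the graph over $J$, with $R\ll1+\lambda/\beta$, and for which we have the identities of linear forms*
$$y-f'(x_0)x=2\mu\lambda^2L_0,\qquad x=aU_0+bL_0\quad\text{with }|a|+|b|\ll\beta.$$

**Proof.** Put
$$r=\frac\beta\lambda,\qquad\xi=\frac{x-x_0}\lambda,\qquad L=\frac{y-f(x_0)-f'(x_0)(x-x_0)}{2\mu\lambda^2}.$$
On the graph we have $0\le\xi\le1$ and $\xi^2/4\le L\le\xi^2$. Let $r_0$ be a small absolute constant. If $r\ge r_0$, take $U=\xi$ and $E=\xi^2$.

Suppose $r<r_0$. By Definition 2.2, on the graph we have
$$L=p_0+p_1\xi+p_2\xi^2+p_3\xi^3+O(r^2),\qquad p_3=O(r).$$
This cubic is bounded on $[0,1]$, so its coefficients are bounded. Evaluating at $\xi=0$, $r$ and $1$ gives successively $p_0=O(r^2)$, $p_1=O(r)$ and $p_2\ge\frac14-O(r)\ge\frac18$. In particular $L=p_2\xi^2+O(r)$.

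Put $c=p_3/(2p_2^2)=O(r)$ and $W=\xi+cL$. On the graph,
$$p_2W^2=p_2\xi^2+p_3\xi^3+O(r^2)=L-p_1\xi+O(r^2).$$
Hence, for a large absolute constant $A$, the polynomials
$$U=\frac W{Ar},\qquad E=\frac{W^2-(L-p_1\xi)/p_2}{(Ar)^2}$$
satisfy $|U|\ll1/r$ and $|E|\le1$ there. Taking linear parts in $\xi=ArU-cL$ gives $x=A\beta U_0-c\lambda L_0$, and $|c|\lambda\ll\beta$. $\square$

**Proposition 2.4.** *There is an absolute integer $K\ge2$ with the following property. Let $J=[x_0,x_0+\lambda]$ be of type $(\mu,\beta)$ with $\beta\ge1$. Suppose that no non-zero $(q,a)\in\mathbb Z^2$ satisfies*
$$|q|\le K\beta,\qquad|a-qf'(x_0)|\le K\mu\lambda^2.\tag{2.4}$$
*Then $\nu(f,J)\ll\log^2(2+\lambda)$.*

**Proof.** The linear map
$$T(x,y)=\Big(\frac x\beta,\ \frac{y-f'(x_0)x}{\mu\lambda^2}\Big)$$
sends $\mathbb Z^2$ to a lattice whose non-zero vectors have length greater than $K$. Take a reduced basis $b_1,b_2$ of this lattice, so that the angle between $b_1$ and $b_2$ lies in $[\pi/3,2\pi/3]$.

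Define $X,Y$ by $T(z)=X(z)b_1+Y(z)b_2$. These are independent integer linear forms, and $|X|,|Y|\le2|T|/K$. Each is therefore a combination of the two components of $T$ with coefficients at most $2/K$ in absolute value. By Lemma 2.3 we can apply Lemma 2.1 with $\eta\ll1/K$ and $R\ll1+\lambda$. Fix $K$ so that $\eta\le1/2$.

Let $n=\nu(f,J)\geq1$. From $|\Delta|\ge1$ and (2.2) we get
$$\Big\lfloor\sqrt{n/2}\Big\rfloor\log2\le\log n+2\log R.$$
Hence $n\ll\log^2(2R)$. $\square$

**Remark.** On a circle of radius $\rho$, the proposition applies to arcs whose length is a small multiple of $\sqrt\rho$. The same exponent occurs in the theorem of Cilleruelo and Córdoba [CC] on circles centred at the origin, which rests on factorization in $\mathbb Z[i]$.

## 3. Arcs with almost rational slope

We now count the intervals on which (2.4) has a solution. Treating such intervals separately is in the tradition of the major arcs of [Hu1]; see also [DU].

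**Proposition 3.1.** *Let $f$ be a convex function of class $C^2$ on an interval. Let $\beta\ge1$ and $\mu\beta\lambda^2\le1$. Let $G$ be a union of $n$ non-overlapping intervals of type $(\mu,\beta)$, each of length at most $\lambda$. Let $\mathcal N(Q)$ be the least number of intervals of length $Q^{-2}$ that cover $f'(G)$. Then*
$$\nu(f,G)\ll\Big(n+\lambda\sum_{Q\le K\beta}\frac{\mathcal N(Q)}Q\Big)\log^2(2+\lambda),$$
*where $Q$ runs through $1,2,4,\dots$.*

**Proof.** First cut each interval into $K$ equal parts. Every subinterval $J$ of such a part satisfies
$$K\mu|J|^2\le\frac1{K\beta}<1.\tag{3.1}$$
It is of type $(\mu,\beta_J)$, where $\beta_J=\min(\beta,2|J|)$. Call $J$ *bad* if $|J|\ge1$ and (2.4), with $\beta_J$ and $|J|$ in place of $\beta$ and $\lambda$, has a non-zero solution.

Bisect bad intervals until none is left. If $B$ bad intervals are met in this process, we end with $Kn+B$ intervals. Each of them either has length less than $1$ or satisfies the hypothesis of Proposition 2.4, so it carries $O(\log^2(2+\lambda))$ lattice points. It remains to estimate $B$.

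Let $J$ be bad, with left endpoint $x_0$. By (3.1) its solution has $q\neq0$. We can thus attach to $J$ a reduced fraction $a/q$ with
$$1\le q\le K\beta_J,\qquad\Big|f'(x_0)-\frac aq\Big|\le\frac{K\mu|J|^2}q\le\frac1{q^2}.\tag{3.2}$$

Fix $a/q$ and $j\ge0$. The bad intervals with $2^j\le|J|<2^{j+1}$ that we meet do not overlap. The function $f'$ is non-decreasing and increases by at least $\mu2^j$ on each of them. By (3.2), at most $O(1+2^j/q)$ of them are attached to $a/q$. If there is one at all, then $q\le2K|J|\ll2^j$, so their number is $O(2^j/q)$. Summing over $j$, we find that $O(\lambda/q)$ bad intervals are attached to $a/q$.

The fractions with $Q\le q<2Q$ are $(2Q)^{-2}$-separated, and those which occur lie within $Q^{-2}$ of $f'(G)$. There are $O(\mathcal N(Q))$ of them. Hence $B\ll\lambda\sum_{Q\le K\beta}\mathcal N(Q)/Q$. $\square$

**Corollary 3.2.** *If an interval $I$ of length $M$ is divided into $n$ intervals of type $(\mu,\beta)$ with $\beta\ge1$, then*
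$$\nu(f,I)\ll\big(n+M\sqrt{\mu\beta}+\sqrt M\big)\log^2(2+M).$$

**Proof.** Put $\lambda=\min(\sqrt M,(\mu\beta)^{-1/2})$. Refine the subdivision into at most $n+M/\lambda$ intervals of length at most $\lambda$. Since $\mathcal N(Q)\le4\mu MQ^2+1$, we have
$$\lambda\sum_{Q\le K\beta}\frac{\mathcal N(Q)}Q\ll\lambda\mu\beta M+\lambda\ll\frac M\lambda.$$
Now apply Proposition 3.1. $\square$

Very flat arcs need only the following familiar fact.

**Lemma 3.3.** *If $f$ is strictly convex and $f''<8|J|^{-3}$ on $J$, then $\nu(f,J)\le2$.*

**Proof.** At three lattice points with abscissae $x_1<x_2<x_3$, the second divided difference of $f$ is a positive integer divided by $(x_2-x_1)(x_3-x_2)(x_3-x_1)$. It is therefore at least $4|J|^{-3}$. It is also a value of $f''/2$. $\square$

## 4. Lightlike curves of osculating circles and parabolas

### 4.1 Two lightlike curves

Consider the functions $\alpha|z|^2+b\cdot z+\alpha'$ of $z\in\mathbb R^2$, or of $z\in\mathbb R$. With the quadratic form $\mathcal L=|b|^2-4\alpha\alpha'$ they form a Minkowski space of dimension $4$, or $3$. Put $\|\cdot\|=\sqrt{|\mathcal L(\cdot)|}$. The functions $e_c(z)=\frac12|z-c|^2$ satisfy
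$$\langle e_c,e_{c'}\rangle=-\tfrac12|c-c'|^2.\tag{4.1}$$
In particular they are lightlike. We attach a curve $\gamma$ to a function $f$ of class $C^2$ in two situations.

**(C) Circles.** Suppose that $|f'|\le1$ and that the curvature $\kappa$ of the graph is monotone. Let $c(x)=(x,f(x))$, let $\mathbf n(x)$ be the upward unit normal, and put
$$\gamma(x)=\kappa(x)e_{c(x)}-\mathbf n(x)\cdot(z-c(x)).$$
This is the equation of the osculating circle, normalized so that $\mathcal L(\gamma)=1$. Thus $\gamma$ is the curve in de Sitter space studied in [LO].

**(P) Parabolas.** Suppose that $f''$ is monotone. Let $c(x)=x$ and $\kappa=f''$, and put
$$\gamma(x)=\kappa(x)e_{c(x)}+f(x)+f'(x)(z-x).$$
This is the Taylor polynomial of degree $2$.

In both cases $\gamma-\kappa e_c$ is of class $C^1$, with derivative $-\kappa\,(e_c)'$. Integration by parts gives
$$\gamma(b)-\gamma(a)=\int_a^be_{c(u)}\,d\kappa(u),\tag{4.2}$$
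so $\gamma$ is lightlike. For $J=[a,b]$ put $d(J)=\|\gamma(b)-\gamma(a)\|$, and let $\sigma$ be the measure $|d\kappa|$. By (4.1) and (4.2),
$$d(J)^2=\frac12\iint_{J\times J}|c(u)-c(v)|^2\,d\sigma(u)\,d\sigma(v).\tag{4.3}$$

**Definition 4.1.** The *upper $\frac12$ dimensional length* of $\gamma$ is
$$V(\gamma)=\sup\sum_i\sqrt{\|\gamma(x_{i+1})-\gamma(x_i)\|},$$
where the supremum is over all subdivisions of the parameter interval.

Langevin and O'Hara take the limit of these sums. We take the supremum because our subdivisions are not arbitrarily fine.

We have $|u-v|\le|c(u)-c(v)|\le\sqrt2\,|u-v|$, so (4.3) gives $d(J)\le|J|\,\sigma(J)$. If $I$ is the parameter interval, the Cauchy–Schwarz inequality yields
$$V(\gamma)^2\le|I|\,\sigma(I).\tag{4.4}$$

### 4.2 Lorentz distance and the type of an interval

**Lemma 4.2.** *Assume (C) or (P). Let $\beta\geq1$, and suppose that $\mu\le f''\le4\mu$ on $J=[a,b]$ and*
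$$\mu|J|^2\le1,\qquad|J|\,d(J)\le\mu\beta^2.$$
*Then $J$ can be divided into at most two intervals of type $(\mu,A\beta)$, where $A\geq1$ is an absolute constant.*

**Proof.** Let $\bar x$ be the barycentre of $\sigma$ on $J$, or any point of $J$ if $\sigma(J)=0$. Put $\omega=\int_J(u-\bar x)^2d\sigma(u)$. By (4.3) we have $\sigma(J)\,\omega\le d(J)^2$. Also $\omega\le\sigma(J)|J|^2$. Therefore $\omega\le|J|\,d(J)\le\mu\beta^2$.

Let $x\in[a,\bar x]$. Evaluating the function $\gamma(x)-\gamma(a)$ at $z=c(x)$ and using (4.2), we get
$$\big|(\gamma(x)-\gamma(a))(c(x))\big|\le\int_a^x(x-u)^2d\sigma(u)\le\omega\le\mu\beta^2.\tag{4.5}$$
We show that $[a,\bar x]$ has the required type. The interval $[\bar x,b]$ is treated in the same way, with $\gamma(b)$ in place of $\gamma(a)$.

In case (P), inequality (4.5) says that $f$ is within $\mu\beta^2$ of the quadratic polynomial $\gamma(a)$, which is what we need.

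In case (C), the function $\gamma(x)$ vanishes at $c(x)$. Put
$$u=x-a,\qquad s=f'(a),\qquad g=f(x)-f(a)-su,\qquad k=\frac{f''(a)}{1+s^2}.$$
Multiplying (4.5) by $\sqrt{1+s^2}$ gives
$$g=\tfrac12f''(a)u^2+ksug+\tfrac12kg^2+O(\mu\beta^2).$$
Here $0\le g\le2\mu|J|^2\le2$ and $k\le4\mu$. So $kg^2\ll\mu$, and $g=\frac12f''(a)u^2+O(\mu|J|+\mu\beta^2)$. Substitute this into the term $ksug$. We have $\mu|J|^2\le1$, and $\mu|J|\le2$ because $|f'|\le1$. Hence
$$g=\tfrac12f''(a)u^2+\tfrac12ksf''(a)u^3+O(\mu\beta^2).$$
The resulting cubic $P$ satisfies $|P'''|\,|J|^2\ll\mu^2|J|^2\le\mu\beta$. $\square$

## 5. Counting lattice points by the $\frac12$ dimensional length

**Theorem 5.1.** *Assume (C) or (P) on a compact interval $I$ of length $M$, and suppose that $\mu\le f''\le4\mu$ on $I$. Then*
$$\nu(f,I)\ll\Big(\mu^{1/7}M^{5/7}V(\gamma)^{2/7}+M\sqrt\mu+\sqrt M+1\Big)\log^2(2+M).$$

**Proof.** Write $V=V(\gamma)$ and let $\beta\ge1$. Divide $I$ from left to right, ending each interval $J$ at the first point where
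$$\mu|J|^2=1\qquad\text{or}\qquad|J|\,d(J)=\mu\beta^2,$$
or at the end of $I$. The process terminates because $d(J)$ is bounded.

At most $M\sqrt\mu$ intervals satisfy the first equality. If $n$ intervals satisfy the second, Hölder's inequality gives
$$n(\mu\beta^2)^{1/3}=\sum|J|^{1/3}\Big(\sqrt{d(J)}\Big)^{2/3}\le M^{1/3}V^{2/3}.$$
By Lemma 4.2 and Corollary 3.2,
$$\nu(f,I)\ll\bigg(\Big(\frac{MV^2}{\mu\beta^2}\Big)^{1/3}+M\sqrt{\mu\beta}+\sqrt M+1\bigg)\log^2(2+M).$$
The first two terms are equal at $\beta_0=(V^4M^{-4}\mu^{-5})^{1/7}$, where their value is $\mu^{1/7}M^{5/7}V^{2/7}$. Take $\beta=\max(1,\beta_0)$. $\square$

The curve of osculating circles and its length $V$ are defined by the same formulas for any arc of class $C^2$. The number $V$ is invariant under isometries of the plane.

**Corollary 5.2.** *Let $\Gamma$ be a convex arc of class $C^2$ and length $\ell\ge2$, with positive monotone curvature. Let $\gamma$ be its curve of osculating circles. Then*
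$$\nu(\Gamma)\ll\big(\ell^{4/7}V(\gamma)^{2/7}+\ell^{1/2}\big)\log^3\ell.$$
*Moreover, $\nu(\Gamma)\ll\ell^{4/7}\log^3\ell$.*

**Proof.** Cut $\Gamma$ at the points where its slope is $\pm1$. After a symmetry of $\mathbb Z^2$, each of the $O(1)$ pieces is the graph of a convex function satisfying (C). On it we have $\kappa\le f''\le2\sqrt2\,\kappa$.

The part where $\kappa\le\ell^{-3}$ has at most two lattice points by Lemma 3.3. The part where $\kappa\ge1$ has bounded length. Divide the rest into $O(\log\ell)$ intervals on which $\mu\le\kappa\le\sqrt2\,\mu$ for some $\mu$.

If such an interval has length $M$, then $M\le\ell$ and $\mu M\le2$. Theorem 5.1 gives the first assertion. By (4.4), the upper $\frac12$ dimensional length over each of these intervals is $O(1)$, which gives the second. $\square$

## 6. Curves with three or four derivatives

### 6.1 Uniform bounds

With one more derivative we can make full use of the cubic term in Definition 2.2.

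**Lemma 6.1.** *Let $f$ be of class $C^3$ on a compact interval $I$ of length $M\ge1$, with $\mu\le f''\le4\mu$. Suppose that $\max|f'''|$ and the total variation of $f'''$ are $O(\mu/M)$. Then*
$$\nu(f,I)\ll\big(\sqrt M+M\sqrt\mu\big)\log^2(2+M).$$

**Proof.** Divide $I$ into $O(\sqrt M)$ intervals $J$ of length at most $\sqrt M$, on each of which $f'''$ varies by at most $\mu M^{-3/2}$. The cubic Taylor polynomial $P$ at an endpoint of $J$ satisfies $|f-P|\le\mu$ and $|P'''|\,|J|^2\ll\mu$. Apply Corollary 3.2 with $\beta=O(1)$. $\square$

**Theorem 6.2.** *Let $D\ge3$ and $N\ge2$. Let $f$ be of class $C^{D-1}$ on a compact interval, with $f^{(D-1)}$ monotone. Suppose that its graph $\Gamma$ contains no segment and lies in a square of side $N$ with sides parallel to the axes. Then*
$$\nu(\Gamma)\ll_D\begin{cases}N^{4/7}\log^3N&\text{if }D=3,\\ N^{1/2}\log^3N&\text{if }D\ge4.\end{cases}$$
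*In particular, this holds for any graph in such a square with $f^{(D)}\neq0$.*

**Proof.** An interval on which $f^{(j)}$ is monotone can be divided into at most two intervals on which $f^{(j)}$ does not change sign, and on these $f^{(j-1)}$ is monotone. After making $O_D(1)$ cuts, we may therefore assume that $f'',\dots,f^{(D-1)}$ are all monotone and do not change sign. Replacing $f$ by $-f$ if necessary, we may assume that $f$ is strictly convex.

Suppose $f''\ge\mu$ on an interval of length $M$. The second difference of $f$ at its endpoints and midpoint lies between $\mu M^2/4$ and $2N$. Thus
$$M\le N,\qquad\mu M^2\le8N.\tag{6.1}$$
So the part where $f''\ge N$ has bounded length. The part where $f''\le N^{-3}$ has at most two lattice points by Lemma 3.3. The rest consists of $O(\log N)$ intervals $I=[a,a+M]$ on which $\mu\le f''\le2\mu$. We estimate each separately.

(1) Let $D=3$. We are in case (P), and (4.4) gives $V(\gamma)^2\le\mu M$. By Theorem 5.1 and (6.1),
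$$\nu(f,I)\ll\big((\mu M^3)^{2/7}+\sqrt N\big)\log^2N\ll N^{4/7}\log^2N.$$

(2) Let $D\ge4$. After a reflection we may assume that $|f'''|$ is non-increasing. Then
$$u\,|f'''(a+u)|\le|f''(a+u)-f''(a)|\le\mu.$$
Put $M_j=2^{-j}M$ for $j\ge1$. As long as $M_j\ge1$, Lemma 6.1 applies to $[a+M_j,a+2M_j]$. These intervals cover $I$ except for an interval of length less than $2$. Summing over $j$ and using (6.1), we get
$$\nu(f,I)\ll\big(1+\sqrt M+M\sqrt\mu\big)\log^2N\ll N^{1/2}\log^2N.\qquad\square$$

**Remark.** No derivative of $\sqrt x$ vanishes on $[1,N]$, and its graph contains $\lfloor\sqrt N\rfloor$ lattice points. The exponent $1/2$ is therefore optimal for every $D\ge4$.

### 6.2 Dilations of a fixed arc

In the next theorem no derivative is assumed to be monotone, and the curvature may have infinitely many zeros. From now on implied constants may depend on $\Gamma$.

**Theorem 6.3.** *Let $\Gamma$ be a strictly convex arc of class $C^k$, where $k=3$ or $4$. Then*
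$$\nu(t\Gamma)\ll t^{4/(k+4)}\log^4t\qquad(t\ge2).$$

**Proof.** We may assume that $\Gamma$ is the graph of a strictly convex function $\phi\in C^k(I)$. Put $g=\phi''\ge0$, $f(x)=t\phi(x/t)$ and $\theta=4/(k+4)$.

(1) For $k=4$ we first reduce to the case where $g'^2\ll g$ on $I$.

Suppose that $g=0$ and $g'\neq0$ at an endpoint. For small $s\ge1/t$, consider the points of $I$ whose distance from this endpoint is between $s$ and $2s$. On the corresponding interval, $f$ satisfies the hypotheses of Lemma 6.1 with $M=ts$ and $\mu\asymp s/t$. Summing over dyadic $s$, we see that a fixed neighbourhood of the endpoint contributes $O(t^{1/2}\log^2t)$ lattice points. We remove this neighbourhood.

Now at each endpoint either $g>0$ or $g=g'=0$. Hence $g$ extends to a non-negative function on $\mathbb R$ whose derivative is Lipschitz, with constant $B$ say. Since $g(x)+g'(x)u+\frac12Bu^2\ge0$ for all $u$, we get $g'^2\le2Bg$.

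Thus, for both values of $k$, we may assume that $g^{1/(k-2)}$ is Lipschitz.

(2) Divide $tI$ into $O(t^\theta)$ intervals $J$ of equal length $\lambda=th$, where $h\asymp t^{-\theta}$. If $\max_Jf''>2\min_Jf''$, then (1) gives $f''\ll h^{k-2}/t$ on $J$. In that case $\lambda^3f''\ll t^2h^{k+1}\ll1$, and Lemma 3.3 gives $\nu(f,J)\ll1$.

On each remaining interval we have $\mu\le f''\le4\mu$ for some $\mu\ll1/t$ which is a power of $2$. If $\mu\le\lambda^{-3}$, then again $\nu(f,J)\ll1$. This leaves $O(\log t)$ values of $\mu$. Fix one, and let $G$ be the union of the corresponding intervals.

Let $P$ be the Taylor polynomial of $f$ of degree $k-1$ at an endpoint of one of them. Then $|f-P|\ll th^k$. For $k=4$, part (1) also gives $|P'''|\lambda^2\ll\sqrt{t\mu}\,h^2$. So these intervals are of type $(\mu,\beta)$ with
$$\beta=A\sqrt{th^k/\mu},$$
where $A$ is a large constant. Since $\mu\ll1/t$ and $t^2h^k\gg1$, we may assume $\beta\ge1$. Moreover,
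$$\mu\beta\lambda^2\ll t^2h^{(k+4)/2}\ll1.\tag{6.2}$$
After cutting each interval into $O(1)$ parts we can apply Proposition 3.1.

(3) To estimate $\mathcal N(Q)$, divide $I$ into $O(Q)$ intervals of length at most $1/Q$. On one that meets $t^{-1}G$ we have $g\ll t\mu+1/Q$, because $g$ is Lipschitz. So $\phi'$ varies there by $O(t\mu/Q+Q^{-2})$. It follows that $\mathcal N(Q)\ll t\mu Q^2+Q$. By (6.2) and $\theta\ge1/2$,
$$\lambda\sum_{Q\le K\beta}\frac{\mathcal N(Q)}Q\ll\lambda t\mu\beta+\lambda\log t\ll\frac t\lambda+\lambda\log t\ll t^\theta\log t.$$
Hence $\nu(f,G)\ll t^\theta\log^3t$. Summing over $\mu$ gives the theorem. $\square$

## 7. Curves with five derivatives

A fifth derivative lets us place the lattice points of somewhat longer arcs on algebraic curves. To count those on a parabola without loss, we need an elementary fact about quadratic congruences.

**Lemma 7.1.** *Let $q\ge1$ and $\gcd(a_2,a_1,a_0,q)=1$. An interval of length $T$ contains $O(Tq^{-1/2})+O_\varepsilon(q^\varepsilon)$ solutions of*
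$$a_2Y^2+a_1Y+a_0\equiv0\pmod q.$$

**Proof.** Fix a solution $Y'$, and let $p^j$ be the exact power of a prime $p$ dividing $q$. Every solution satisfies
$$(Y-Y')\big(a_2(Y+Y')+a_1\big)\equiv0\pmod{p^j}.$$
If $p\mid a_2$, then $p\nmid a_1$, since otherwise $p$ would divide $a_0$ too. In this case $Y\equiv Y'\pmod{p^j}$.

If $p\nmid a_2$, the condition reads $(Y-Y')(Y-Y'')\equiv0\pmod{p^j}$ for some $Y''$. When $j$ is even and $Y'\equiv Y''\pmod{p^{j/2}}$, it confines $Y$ to one class modulo $p^{j/2}$. Otherwise one of the two factors is divisible by $p^{\lfloor j/2\rfloor+1}$.

In every case $Y$ lies in at most two classes modulo a power of $p$, of total density at most $\max(1,2p^{-1/2})\,p^{-j/2}$. The first factor equals $1$ for $p\ge5$. By the Chinese remainder theorem, the solutions lie in $O_\varepsilon(q^\varepsilon)$ progressions of total density $O(q^{-1/2})$. $\square$

**Theorem 7.2.** *Let $\Gamma$ be an arc of class $C^5$ with nowhere vanishing curvature. Then $\nu(t\Gamma)\ll t^{1/2}$ for $t\ge1$.*

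**Proof.** We may assume that $t$ is large and that $\Gamma$ is the graph of $\phi\in C^5$ with $\phi''>0$. Put
$$f(x)=t\phi(x/t),\qquad H=t^{1/200},\qquad h=Ht^{-1/2}.$$
The domain of $f$ is covered by $O(1/h)$ subintervals $J=[x_0,x_0+th]$. It suffices to prove $\nu(f,J)\ll H$ for each.

Use the affine coordinates
$$u=\frac{x-x_0}t,\qquad w=\frac{y-f(x_0)-f'(x_0)(x-x_0)}t.$$
On the graph over $J$ we have $w=g_2u^2+g_3u^3+g_4u^4+O(h^5)$, with $g_2\asymp1$ and $g_3,g_4\ll1$. The osculating conic is given by
$$\Phi=g_2u^2+buw+cw^2-w,\qquad b=\frac{g_3}{g_2},\quad c=\frac{g_4-bg_3}{g_2^2}.$$
On the graph over $J$,
$$|u|\le h,\qquad w\ll h^2,\qquad\Phi\ll h^5.\tag{7.1}$$

(1) *The lattice points lie on a quartic.* There are $15$ monomials in $x,y$ of degree at most $4$, and their degrees add up to $40$. Consider their determinant at any $15$ lattice points of the graph over $J$.

By two triangular changes of basis, we pass first to the monomials in $u,w$, and then to the polynomials
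$$u^\epsilon w^i\Phi^j\qquad(\epsilon\in\{0,1\},\ \epsilon+i+2j\le4).$$
Together these multiply the determinant by a factor comparable to $t^{-40}$. Over this last basis we have $\sum j=7$ and $\sum\epsilon=6$, so $\sum(\epsilon+2i+5j)=80+7-6=81$. By (7.1), the original determinant is
$$O(t^{40}h^{81})=O(t^{-19/200}).$$
Being an integer, it vanishes.

By Cramer's rule, all the lattice points over $J$ are zeros of a non-zero integer polynomial of degree at most $4$, with coefficients of size $t^{O(1)}$. Let $F$ be one of its primitive irreducible factors. The coefficients of $F$ also have size $t^{O(1)}$.

A line meets the graph at most twice. If $F$ is not absolutely irreducible, it has $O(1)$ rational zeros. So we may assume that $F$ is absolutely irreducible of degree $d\in\{2,3,4\}$.

(2) *The case $d\ge3$.* We combine Lemma 2.1 with the $p$-adic divisibility argument of Heath-Brown [HB].

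Discard the $O(1)$ singular points of $F=0$. At each remaining lattice point, $F_x$ or $F_y$ is a non-zero integer of size $t^{O(1)}$, and so has $O(1)$ prime factors in $[H,2H]$. We can therefore fix $O(1)$ primes in $[H,2H]$ such that each point is non-singular modulo at least one of them. Modulo such a prime $p$, the polynomial $F$ has at most $dp\ll H$ zeros. It suffices to show that $O(1)$ of our points reduce to any given non-singular zero.

Let $S$ consist of $n$ such points, and form $\Delta$ with $X=x$ and $Y=y$. By Bézout's theorem, a polynomial of degree at most $m<n/d$ which vanishes on $S$ is divisible by $F$. Hence $\dim\mathcal P_m\ge dm-2$ for $m<n/d$. The remaining terms of (2.1) add up to $O(1)$, because the dimension increases strictly. Thus
$$\Sigma(S)\le\frac{n^2}6+O(n).$$

By Taylor's formula, $J$ is of type $(\mu,\beta)$ with $\mu\asymp1/t$ and $\beta\asymp H^2$. Also $\mu|J|^2\asymp H^2$ and $f'\ll1$. Lemmas 2.3 and 2.1 therefore apply with $\eta\ll H^2$ and $R\ll t$, and give
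$$|\Delta|\ll_nH^{n^2/3+O(n)}.\tag{7.2}$$

On the other hand, suppose for instance that $p\nmid F_y$ on $S$, and fix $(x_1,y_1)\in S$. By Hensel's lemma, $y$ is given on $S$ by a power series in $x-x_1$ with coefficients in $\mathbb Z_p$. The same is then true of each monomial $M_j$. When $\Delta$ is expanded multilinearly in these series, every non-zero term involves $n$ distinct powers of $x-x_1$. Since $p\mid x-x_1$ on $S$, it follows that $p^{n(n-1)/2}$ divides $\Delta$.

As $\Delta\neq0$ and $p\ge H$, this contradicts (7.2) when $n$ is a sufficiently large constant and $t$ is large.

(3) *Ellipses and hyperbolas.* Completing squares maps our lattice points injectively to integer solutions of $X^2-\delta Y^2=m$. Here $\delta m\neq0$, and $\delta,m,X,Y$ have size $t^{O(1)}$. The number of solutions of such an equation with $|X|,|Y|\le T$ is $O_\varepsilon((|\delta m|T)^\varepsilon)$ ([VW], Lemma 3.5). This case contributes $O(H)$.

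(4) *Parabolas.* In suitable unimodular coordinates $X,Y$ we have
$$F=a_2Y^2+a_1Y+a_0-qX,\qquad a_2\neq0,\quad q\ge1.$$
Along $F=0$, the functions $u,w$ are polynomials in $Y$ of degree at most $2$. Their coefficients of $Y^2$ form the vector $\frac{a_2}{qt}(v_1,v_2)$, where $(v_1,v_2)$ is the value of $(x,\,y-f'(x_0)x)$ at the lattice vector with $X=1$, $Y=0$. In particular $|v_1|+|v_2|\gg1$. The coefficient of $Y^4$ in $\Phi$ is
$$\Big(\frac{a_2}{qt}\Big)^2\big(g_2v_1^2+bv_1v_2+cv_2^2\big).$$

If $|v_2|$ is less than a small constant times $|v_1|$, this coefficient is $\gg(qt)^{-2}$. Otherwise the coefficient of $Y^2$ in $w$ is $\gg(qt)^{-1}$ in absolute value. By (7.1), in either case $Y$ lies within $O(h\sqrt{qt})=O(H\sqrt q)$ of a complex root of the polynomial concerned.

So $Y$ lies in at most four intervals of length $O(H\sqrt q)$. It also determines the point and satisfies the congruence of Lemma 7.1. Since $q\le t^{O(1)}$, there are $O(H)$ such points. $\square$

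**Remark.** For the arc $y=x^2$, $0\le x\le1$, and $t=n^2$, the dilation contains the $n+1$ lattice points $(jn,j^2)$ with $0\le j\le n$. Theorem 7.2 is therefore sharp up to the constant.

## References

[BP] E. Bombieri and J. Pila, *The number of integral points on arcs and ovals*, Duke Math. J. 59 (1989), 337–357.

[CC] J. Cilleruelo and A. Córdoba, *Trigonometric polynomials and lattice points*, Proc. Amer. Math. Soc. 115 (1992), 899–905.

[DU] J.-M. Deshouillers and A. Ubis, *Integral points on convex curves*, arXiv:1810.01154.

[Fe] M. Fekete, *Über die Verteilung der Wurzeln bei gewissen algebraischen Gleichungen mit ganzzahligen Koeffizienten*, Math. Z. 17 (1923), 228–249.

[HB] D. R. Heath-Brown, *The density of rational points on curves and surfaces*, Ann. of Math. 155 (2002), 553–598.

[Hua] J.-J. Huang, *Integral points close to a space curve*, Math. Ann. 374 (2019), 1987–2003.

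[Hu1] M. N. Huxley, *Area, Lattice Points, and Exponential Sums*, Oxford University Press, 1996.

[Hu2] M. N. Huxley, *The integer points in a plane curve*, Funct. Approx. Comment. Math. 37 (2007), 213–231.

[Ja] V. Jarník, *Über die Gitterpunkte auf konvexen Kurven*, Math. Z. 24 (1926), 500–518.

[LO] R. Langevin and J. O'Hara, *Conformal arc-length as $\frac12$ dimensional length of the set of osculating circles*, arXiv:0803.1060.

[Pi] J. Pila, *Geometric postulation of a smooth function and the number of rational points*, Duke Math. J. 63 (1991), 449–463.

[Sc] W. M. Schmidt, *Integer points on curves and surfaces*, Monatsh. Math. 99 (1985), 45–72.

[SD] H. P. F. Swinnerton-Dyer, *The number of lattice points on a convex curve*, J. Number Theory 6 (1974), 128–135.

[VW] R. C. Vaughan and T. D. Wooley, *Further improvements in Waring's problem*, Acta Math. 174 (1995), 147–240.

[Wu] T. Wu, *Counting integral points near curves: an exposition*, arXiv:2608.29643.

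[Za] V. P. Zaharjuta, *Transfinite diameter, Čebyšev constants, and capacity for compacta in $\mathbb C^n$*, Math. USSR Sbornik 25 (1975), 350–364.
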